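\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\MZ}{\mathsf{M}\mathbb{Z}}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\DeclareMathOperator*{\colim}{colim}

\title{Algebraic cobordism of regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

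\begin{document}

\maketitle

\begin{abstract}
We show that for a regular quasi-projective scheme over a Dedekind domain or a field, the geometric part of algebraic cobordism is the cobordism ring of projective quasi-smooth derived schemes. We also prove Voevodsky's conjecture that the geometric part is the Lazard ring for every regular local ring. No prime is inverted, and resolution of singularities is not used. The method is to approximate Riemann--Zariski spaces by toric varieties.
\end{abstract}

\section{Introduction}

The motivic spectrum $\MGL$ is the algebraic analogue of the Thom spectrum of complex cobordism. Its geometric part is the graded ring $\MGL^{2*,*}(X)$. The Pontryagin--Thom theorem suggests that this ring consists of cobordism classes of schemes over $X$. Quillen's theorem suggests that it is the Lazard ring $L$ when $X$ is small enough, and Voevodsky conjectured this for spectra of regular local rings \cite[Conjecture 1]{Voe}.

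Levine \cite{Lev} proved the first statement for smooth varieties in characteristic $0$, using the cobordism groups of Levine and Morel. The second is known for fields. It is due to Hoyois \cite{Hoy15} after inverting the characteristic, and it follows integrally from the recent proof of the Hopkins--Morel isomorphism by Bachmann and Hopkins \cite{BH}. Spitzweck \cite[Theorems 6.5 and 6.7]{Spi} computed the geometric part for Dedekind domains and for local rings regular over a discrete valuation ring, with the residue characteristics inverted. Chen and Ding \cite{CD} deduce the whole conjecture from the resolution of singularities announced in December 2026.

Over a general base the natural cycles are quasi-smooth derived schemes, an idea of Lowrey and Sch\"urg \cite{LS}. Annala and Yokura \cite{AY} define a ring $\Omega^*(X)$, called universal precobordism, from projective quasi-smooth $X$-schemes and the double point relation. The comparison of derived cobordism with $\MGL$ is among the open problems in \cite[\S 9.1]{AnnT}. Our main result is the following (Theorem \ref{main}).

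\begin{theoremA}
Let $X$ be a regular scheme which is quasi-projective over a ring essentially of finite type over a Dedekind domain or a field. Then the natural map $\Omega^*(X)\to\MGL^{2*,*}(X)$ is an isomorphism, and $\MGL^{p,q}(X)=0$ for $p>2q$.
\end{theoremA}

This extends Levine's theorem integrally to positive and mixed characteristic, ramified schemes included. We know of no earlier proof, even one assuming resolution of singularities. The same argument removes that assumption from the theorem of Chen and Ding (Theorem \ref{voev}).

\begin{theoremB}
For every regular local ring $R$ the map $L\to\MGL^{2*,*}(\Spec R)$ is an isomorphism.
\end{theoremB}

We compare the two theories in the limit over all modifications of $X$. There every class is a polynomial in first Chern classes, and every relation comes from a toric variety. For $\MGL$ this is Theorem \ref{toric}, which rests on a computation for valuation rings (Theorem \ref{log}). For $\Omega^*$ the required statement is Proposition \ref{divisorial}. We return to $X$ by pushing forward along a modification that is a local complete intersection (Theorem \ref{lci}). The only recent result that we use is the theorem of Bachmann and Hopkins.

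Several ideas come from elsewhere. Lemma \ref{disc} is a form of MacLane's argument with key polynomials \cite{Mac}, and the models built from it are tropical compactifications in the sense of Tevelev \cite{Tev}. Section \ref{secval} uses a motivic form of the logarithmic cohomology of Kato and Nakayama \cite{KN}. Testing $\A^1$-invariance on valuation rings follows \cite{BEM}. Theorem \ref{toric} is in the spirit of Mikami's tropical description of rational Chow groups \cite{Mik}. The residual intersection argument in Lemma \ref{link} and Proposition \ref{nil}(1) is that of Chen and Ding \cite[Theorem 3.1]{CD}, adapted to a general formal group law. They also descend by birational traces.

\section{Preliminaries}

A \emph{modification} is a projective birational morphism of integral schemes. Fields count as Dedekind domains. We write $L_+\subset L$ for the ideal generated by the elements of positive degree.

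We use the stable $\infty$-category $\SH(S)$ for quasi-compact quasi-separated $S$. Base change, homotopy purity, nil-invariance and continuity hold as in \cite[Appendix C]{Hoy14}. We write $\Gamma(S,E)$ for the spectrum of maps from the sphere to the pullback of $E$ to $S$, and put $E\{n\}=\Sigma^{2n,n}E$. Thus $\pi_j\Gamma(S,\MGL\{n\})=\MGL^{2n-j,n}(S)$. The functors $\Gamma(-,E)$ satisfy cdh descent \cite{Cis} and excision for Milnor squares \cite{EHIK2}. The spectrum $\MGL$ is cellular \cite{DI}.

Equivalences of sheaves of spectra can be tested on stalks in the following cases:
\begin{itemize}
\item on spectral spaces and small Nisnevich sites of finite Krull dimension \cite[\S 3]{CM};
\item for cdh sheaves commuting with filtered colimits of rings, over a base of finite valuative dimension, where the stalks are the values on henselian valuation rings \cite[\S 2.4]{EHIK1}.
\end{itemize}
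Localizations and integral quotients of henselian valuation rings are henselian. We apply the first case to the Riemann--Zariski space of an integral scheme. This is the limit of its modifications, and its local rings are valuation rings. A compatible system of sheaves on the modifications gives a sheaf on the limit by taking colimits of sections.

\begin{proposition}\label{point}
Let $S$ be $\Spec\Z$ or the spectrum of a field. Then $\MGL^{p,q}(S)=0$ for $p>2q$, and $L\cong\MGL^{2*,*}(S)$. For a field $k$ the $L$-module $\MGL^{2*-1,*}(k)$ is generated by $k^\times$.
\end{proposition}

\begin{proof}
By \cite[Theorems 7.2 and 7.3]{BH} we have $\MGL/(x_1,x_2,\dots)\cong\MZ$ and $s_j\MGL\cong\MZ\{j\}\otimes L_j$ over any base. The slice spectral sequence for $S$ converges, by \cite[\S 8]{Hoy15} and \cite[Corollaries 5.9 and 6.2]{Spi}. The $j$-th slice contributes $H^{p+2j,q+j}(S)\otimes L_j$ to $\MGL^{p,q}(S)$. The only nonzero group $H^{a,b}(S)$ with $a\ge2b$ is $H^{0,0}=\Z$, and its contribution is realized by $L$. For a field the only nonzero group with $a=2b-1$ is $H^{1,1}=k^\times$.
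\end{proof}

Our derived schemes are quasi-projective over a Noetherian ring of finite dimension. The group $\Omega^c(Z)$ is generated by the classes $[Y]$ of projective quasi-smooth morphisms $Y\to Z$ of virtual codimension $c$, additively in disjoint unions. The relations are
\begin{equation}\label{dp}
[V_0]=[D_1]+[D_2]-[\P_{D_1\cap D_2}(\cO(D_1)\oplus\cO)]
\end{equation}
for projective quasi-smooth $V\to Z\times\P^1$ whose fibre $V_\infty$ is a sum $D_1+D_2$ of virtual Cartier divisors on $V$.

We use the following results of \cite{AY,Ann}. The rings $\Omega^*(Z)$ have pullbacks and projective quasi-smooth direct images, with base change and the projection formula. The projective bundle formula holds. There are nilpotent Chern classes satisfying the Whitney formula. The top Chern class $e(\mathcal E)$ is the class of the derived zero locus of any section of $\mathcal E$. First Chern classes obey a formal group law, so $\Omega^*(Z)$ is an $L$-algebra. Sending $f\colon Y\to Z$ to the rank of $Rf_*\cO_Y$ defines a ring homomorphism, the \emph{rank}. We call a class \emph{divisorial} if it is a polynomial over $L$ in first Chern classes of line bundles.

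There are two formal consequences.
\begin{itemize}
\item[(P)] The direct image along $\P(\mathcal E)\to Z$ of a power of $c_1(\cO(1))$ is a universal series over $L$ in the Chern classes of $\mathcal E$. Modulo $L_+$ it is the usual Segre class. Indeed, the diagonal of $\P(\mathcal E)$ is the zero locus of a section of a tautological bundle, and its coefficient matrix is inverse to the matrix of these direct images.
\item[(B)] Let $\pi$ be the derived blow-up \cite{KR} of a quasi-smooth closed immersion $i$. Then $\pi_*1-1$ is the image under $i_*$ of a universal series over $L$ in the Chern classes of the normal bundle. This follows from (P) and from \eqref{dp} for the deformation to the normal bundle.
\end{itemize}
The Gysin maps of \cite{DJK,Kha} define a natural homomorphism
$$\vartheta\colon\Omega^*(Z)\to\MGL^{2*,*}(Z)$$
compatible with direct images and Chern classes. The relation \eqref{dp} holds in the target by the formal group law and (P), as in \cite{LP}.

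\section{Complete intersection models}

Let $f$ and $\phi$ be polynomials in $x$ over a field, with $\deg\phi>0$. Write $f=\sum a_k\phi^k$ with $\deg a_k<\deg\phi$. The nonzero summands are the \emph{$\phi$-terms} of $f$. We say that $f$ \emph{expands over} a set $\cF$ of nonconstant polynomials if, for all $\phi\in\cF$, each nonzero $a_k$ is a constant times a product of members of $\cF$. A sequence $x=f_0,f_1,\dots,f_m$ of pairwise non-associate irreducible polynomials is \emph{closed} if each $f_i$ with $i>0$ expands over its predecessors.

\begin{lemma}\label{closed}
Every finite set of irreducible polynomials is contained, up to constants, in a closed sequence ordered by degree. If the set has a unique member of largest degree $\ge2$, the sequence can be chosen with the same property.
\end{lemma}

\begin{proof}
Adjoin $x$, and let $d$ decrease from the largest degree to $1$. For all members $\phi$ and $f$ with $d=\deg\phi\le\deg f$, adjoin the irreducible factors of the coefficients $a_k$. These have degree $<d$.
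\end{proof}

Let $\K$ be an algebraically closed valued field, with the valuation written multiplicatively. We write $a\sim b$ if $a=b$ or $|a-b|<|a|$, and use the same notation coordinatewise for tuples. Monomials take equivalent values at equivalent points of a torus. Hence such points have the same reduction, with values in the residue field, on every toric model.

\begin{lemma}\label{disc}
Let $f\ne0$ in $\K[x]$ expand over a nonempty finite set $\cF$. Let $\xi\in\K$ be a root of no member of $\cF$, and put
$$\mu=\min_{\phi\in\cF}\ \max\{|m(\xi)| : m\text{ a $\phi$-term of }f\}.$$
If $|c-f(\xi)|<\mu$, there is a $\xi'\in\K$ with $f(\xi')\sim c$ and $\phi(\xi')\sim\phi(\xi)$ for all $\phi\in\cF$.
\end{lemma}

\begin{proof}
We have $|f(\xi)|\le\mu$. If equality holds, take $\xi'=\xi$. Otherwise $|f(\xi)|$ and $|c|$ are both less than $\mu$.

Let $|\rho|$ be the least distance from $\xi$ to a root of a member of $\cF$. Among the members with a root at this distance, choose $\phi$ of least degree. For $\psi\in\cF$ the polynomial $\psi(\xi+\rho u)/\psi(\xi)$ has integral coefficients. Its reduction is $1$ if $\deg\psi<\deg\phi$, and is a nonconstant polynomial $\bar\phi(u)$ if $\psi=\phi$.

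Let $m$ be a $\phi$-term of $f$ of largest absolute value at $\xi$. Then $(f(\xi+\rho u)-c)/m(\xi)$ has integral coefficients. Its reduction is a nontrivial linear combination of powers of $\bar\phi(u)$, so it is nonzero, and it vanishes at $u=0$. Hence the polynomial has a root $u$ with $|u|<1$. Take $\xi'=\xi+\rho u$.
\end{proof}

\begin{theorem}\label{lci}
Let $X$ be a regular integral scheme, quasi-projective over a ring essentially of finite type over a Dedekind domain $B$. Every modification of $X$ is dominated by a modification $Y\to X$ which is a local complete intersection morphism.
\end{theorem}

\begin{proof}
Replacing $B$ by a residue field if necessary, we may assume that the function field $K$ of $X$ contains the fraction field $K_0$ of $B$. Let $S\subset K^\times$ be finite. We construct an integral projective $B$-scheme $Y$ with function field $K$, regularly immersed in a regular scheme, on which every element of $S$ defines a morphism to $\P^1$.

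This suffices. Spread out the given modification and close it up in a projective space over $B$. If $S$ contains the ratios of the coordinates, then $Y$ dominates this closure. A morphism of finite type from a scheme with complete intersection local rings to a regular scheme is a local complete intersection.

\emph{Coordinates.} Write $K=K_0(x_1,\dots,x_n)$ and $K_i=K_0(x_1,\dots,x_i)$, with $x_i\notin K_{i-1}$. Put $S_n=S$. By descending induction we choose closed sequences $\cF_i$ of monic polynomials over $K_{i-1}$ and finite sets $S_{i-1}\subset K_{i-1}^\times$.

If $x_i$ is transcendental over $K_{i-1}$, let $\cF_i$ contain the irreducible factors of the numerators and denominators of the elements of $S_i$. If $x_i$ has minimal polynomial $g_i$, write the elements of $S_i$ as polynomials of degree $<\deg g_i$. Let $\cF_i$ contain their factors and end with $g_i$, all other members having smaller degree. In both cases let $S_{i-1}$ consist of the constants in these factorizations and in the expansions within $\cF_i$.

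Let $\fp_1,\dots,\fp_k$ be the primes of $B$ at which some element of $S_0$ is not a unit, and let $\Spec A_0$ be their complement. Introduce a variable $U_f$ for each $f\in\cF_i$ other than $g_i$, and put $U_{g_i}=0$. Let $N$ be the number of variables. By a monomial we mean a Laurent monomial in them with coefficient in $A_0^\times$.

Each element of $S_i$ is the value at $U_f=f(x_i)$ of a monomial in the variables of levels $\le i$. Fix such monomials. For $\phi$ preceding $f$ in $\cF_i$, the $\phi$-terms of $f$ then become monomials in the variables preceding $f$, and we have a relation
$$\rho_{f,\phi}=U_f-\sum(\text{$\phi$-terms of }f).$$
Let $A_i\subset K_i$ be generated over $A_{i-1}$ by $x_i$ and the inverses of the $f(x_i)$, $f\ne g_i$. It is a localization of $A_{i-1}[x]$ or of $A_{i-1}[x]/(g_i)$. Choose one predecessor $\phi$ for each $f\ne x$. By induction along the sequences, the resulting relations define $\Spec A_n$ in the torus $\mathbb G_{m,A_0}^N$, whatever the choice. Their number $r$ is the codimension of $\Spec A_n$.

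\emph{The ambient scheme.} Choose a smooth toric scheme $P$ over $\Z$ with torus $\Gm^k\times\Gm^N$, projective over $\A^k$. Locally on $\Spec B$ choose generators $p_i$ of the $\fp_i$, and form $P\times_{\A^k}\Spec B$. A change of generators is absorbed by the action of $\Gm^k$. So these schemes glue to a projective $B$-scheme $P_B$ containing $\mathbb G_{m,A_0}^N$.

Near $\fp_i$ the scheme $P_B$ is a hypersurface $p_i=\theta$ in a smooth toric $B$-scheme, where $\theta$ is a character. At a point over $\fp_i$, this equation and the boundary coordinates vanishing there are part of a regular system of parameters. Thus $P_B$ is regular and the torus is dense in it.

We choose the fan so fine that on each invariant affine open the following monomials are totally ordered by divisibility: $1$, the variables, all terms of all relations, and the monomials representing $S$. Let $Y$ be the closure of $\Spec A_n$ in $P_B$. Each element of $S$ then defines a morphism $Y\to\P^1$.

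\emph{Local equations.} Work in an invariant affine open around a point $y\in Y$. For each $f\neq x$ and each predecessor $\phi$, let $\mu_{f,\phi}$ be a $\phi$-term dividing the others. Choose $\phi$ so that $\mu_f=\mu_{f,\phi}$ is divisible by all $\mu_{f,\phi'}$. The function $U_f/\mu_f$ is regular on $Y$ near $y$, and either it or its inverse is regular on the affine open. So it is regular on a neighbourhood of $y$ in $P_B$, and so is $e_f=\rho_{f,\phi}/\mu_f$.

We claim that every common zero $y'$ of the $e_f$ in this neighbourhood lies on $Y$. The point $y'$ is the centre of a point $z\in(\K^\times)^N$, for some algebraically closed valued field $\K\supset K_0$. Put $z_{g_i}=0$. We construct $\xi_1,\dots,\xi_n\in\K$ with $f(\xi_i)\sim z_f$ for all $f\in\cF_i$.

Suppose $\xi_1,\dots,\xi_{i-1}$ have been found. They define a homomorphism $A_{i-1}\to\K$, along which we specialize $\cF_i$. Start with $\xi_i=z_x$, and assume the condition holds for the predecessors of $f$. Then the terms of $f$ have equivalent values at $\xi_i$ and at $z$. Since $|e_f(z)|<1$, we get $|z_f-f(\xi_i)|<|\mu_f(z)|$. The right side is the number $\mu$ of Lemma \ref{disc}. That lemma lets us change $\xi_i$ so that the condition also holds for $f$.

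Thus $z$ is equivalent to a $\K$-point of $\Spec A_n$, and $y'\in Y$. So the $r$ functions $e_f$ define a subscheme of codimension $r$ in a regular scheme. It is a local complete intersection and has no embedded points. It has the same support as $Y$ and agrees with $Y$ on the torus, so it equals $Y$ near $y$.
\end{proof}

\section{Valuation rings}\label{secval}

For a commutative monoid $Q$ we put $\A_Q=\Spec\Z[Q]$. An integral monoid $Q$ is \emph{valuative} if it contains $q$ or $q^{-1}$ for each $q\in Q^{\rm gp}$. The aim of this section is the following result.

\begin{theorem}\label{log}
Let $W$ be a valuation ring of finite rank with fraction field $K$. Let $Q$ be a valuative monoid and $Q\to W\setminus0$ a homomorphism which is bijective modulo units. Let $\phi\colon\Spec W\to\A_Q$ and $j\colon\A_{Q^{\rm gp}}\to\A_Q$ be the induced morphisms. Then
$$\Gamma(W,\phi^*j_*\MGL\{n\})\to\Gamma(K,\MGL\{n\})$$
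is an equivalence for all $n$.
\end{theorem}

We invert one element at a time, and we first treat the sphere spectrum. For the rest of this section all schemes lie over $\Z[t]$. A \emph{monomial scheme} $P$ is glued from schemes $\A_Q$ along monomial localizations, with $t$ a monomial. Let $\Lambda_P\in\SH(P)$ be the direct image of the sphere spectrum of $P[1/t]$. For $\phi\colon Y\to P$ put
$$H_n(Y\to P)=\Gamma(Y,\Gm^{\wedge n}\wedge\phi^*\Lambda_P).$$
This is contravariant in the arrow $Y\to P$. By continuity it turns cofiltered limits with affine transition maps into colimits. We write $\langle t\rangle_Q$ for the monoid of divisors in $Q$ of powers of $t$.

\begin{lemma}\label{monoid}
Let $Q$ be a valuative monoid containing $t$. Then $\Lambda_{\A_Q}$ is a filtered colimit of pullbacks of spectra $\Lambda_P$, where $P=\A^k\times\Gm$ has coordinates $y_a,u$ and $t=u\prod y_a^{e_a}$ with all $e_a>0$. If $Q\to Q'$ is a homomorphism of valuative monoids and $\langle t\rangle_Q\to\langle t\rangle_{Q'}$ is bijective modulo units, then $\Lambda_{\A_{Q'}}$ is the pullback of $\Lambda_{\A_Q}$.
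\end{lemma}

\begin{proof}
The monoid $Q/Q^\times$ is a filtered union of free submonoids \cite[Theorem 6.1.31]{GR}. So $Q$ is a filtered union of submonoids $Q^\times\times\N^m$ containing $t$. In such a submonoid write $t=u\prod_{a\le k}y_a^{e_a}$ with $e_a>0$. By homotopy purity, the direct image of the sphere from the complement of $y_1\cdots y_k=0$ is the smash product of the direct images for the single $y_a$. It commutes with every base change in the remaining coordinates. Continuity gives the first claim. The colimit depends only on $\langle t\rangle_Q$ modulo units, which gives the second.
\end{proof}

For a ring $R$ let $\A_R$ be the scheme attached to its multiplicative monoid. There is a tautological morphism $\Spec R\to\A_R$. The functor $R\mapsto H_n(\Spec R\to\A_R)$ commutes with filtered colimits. Let $G_n$ be its cdh sheafification on schemes of finite type over $\Z[t]$, extended to other schemes by continuity.

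Every morphism $\Spec R\to\A_Q$ factors canonically through $\A_R$. So there are maps
$$H_n(Y\to P)\to G_n(Y),$$
natural for monomial morphisms of $P$. Applied to $\mathbb G_{m,R}\to\A_R\times\Gm$, they give bonding maps $G_n\to\Omega_{\Gm}G_{n+1}$.

If $t$ is invertible on $Y$, then $G_n(Y)=\Gamma(Y,\Gm^{\wedge n})$. If $t=0$ on $Y$, then $G_n(Y)=0$, because the monomial $[0]$ is an idempotent of $\Z[R]$ which vanishes on $\Spec R$. By cdh descent, $G_n$ therefore inverts proper morphisms that are isomorphisms away from $t=0$.

\begin{lemma}\label{value}
Let $W$ be a valuation ring with $t\neq0$ which is henselian or of finite rank. Let $Q\to W\setminus0$ be a homomorphism from a valuative monoid such that $\langle t\rangle_Q\to\langle t\rangle_{W\setminus 0}$ is bijective modulo units. Then $H_n(\Spec W\to\A_Q)\to G_n(W)$ is an equivalence.
\end{lemma}

\begin{proof}
Suppose $W$ is henselian. Then sheafification does not change the value at $W$, and $\Spec W$ maps to the open and closed subscheme $\A_{W\setminus0}$ of $\A_W$. So Lemma \ref{monoid} applies. In the other case both sides are Nisnevich sheaves on \'etale $W$-schemes. Their stalks are the values on henselian valuation rings with the same value groups as the localizations of $W$. The first case applies to these, with the corresponding localizations of $Q$.
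\end{proof}

\begin{proposition}\label{line}
Let $W$ be a valuation ring of finite rank such that $K=W[1/t]$ is a field, and put $M=W\setminus0$. For every quasi-compact open $U\subset\A^1_W$ the map $H_n(U\to\A_M)\to G_n(U)$ is an equivalence.
\end{proposition}

\begin{proof}
Represent the irreducible polynomials of $K[x]$ by primitive ones in $W[x]$. Let $\cF$ be a finite set of these containing $x$, and regard $M\times\N^{\cF}$ as a submonoid of $W[x]$. Consider the schemes $P$ obtained from $\A_{M\times\N^\cF}$ by successively blowing up finitely generated monomial ideals that contain a power of $t$.

The scheme $P_W=P\times_{\A_M}\Spec W$ is flat over $W$, since every fractional ideal of $M$ is a filtered union of principal ones. Its generic fibre is $\A_K^\cF$. Let $Y\subset P_W$ be the closure of the curve $x\mapsto(f(x))_{f\in\cF}$. Then $Y\to\A^1_W$ is a modification and an isomorphism away from $t=0$. As $\cF$ and $P$ vary, the arrows $Y\to P$ form a cofiltered system.

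Let $\K\supset K$ range over algebraically closed valued fields whose valuation ring contains $W$. Every point of $P_W$ is the centre of some $z\in(\K^\times)^\cF$. We call $P$ \emph{good} if the following two conditions hold.
\begin{itemize}
\item[(i)] If $z\in(\K^\times)^\cF$ has a centre lying on $Y$, then $z\sim(f(\xi))_{f\in\cF}$ for some $\xi\in\K$ with $|\xi|\le1$.
\item[(ii)] The map $H_n(U\to\A_M)\to H_n(Y_U\to P)$ is an equivalence.
\end{itemize}
For $\cF=\{x\}$ the scheme $\A_M\times\A^1$ is good, by smooth base change.

\emph{Further blow-ups.} Let $P$ be good and let $b\colon P'\to P$ be a further blow-up, with the same $\cF$. A point of $Y\times_PP'$ is the centre of some $z$. By (i) it is also the centre of a point of the curve. So $Y\times_PP'$ and $Y'$ have the same points. Since $b$ is an isomorphism away from $t=0$, we have $b_*\Lambda_{P'}=\Lambda_P$. Proper base change and nil-invariance now show that $P'$ is good.

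\emph{Adding a polynomial.} Let $P$ be good for $\cF$, and let $f\notin\cF$ be irreducible and expand over $\cF$. For $\phi\in\cF$ the $\phi$-terms of $f$ have no common root, since this would be a root of $f$ and of a member of $\cF$. So for large $e$ their $W[x]$-span contains $t^e$. Let $\fa_\phi$ be the fractional monomial ideal generated by these terms and $t^e$.

After further blow-ups, the $\fa_\phi$ and the unit ideal are invertible and locally totally ordered by inclusion. Let $\fa$ be their intersection, and $\mu$ a local monomial generator. Then $f/\mu$ is regular on $Y$.

Let $P'$ be the blow-up of $P\times\A^1$ along $\fa+(f)$, where $f$ is the new coordinate. It contains as an open subscheme the line bundle over $P$ with fibre coordinate $f/\mu$. The closure $Y'$ is the graph of $f/\mu$ in this line bundle. So $Y'\cong Y$, and (ii) holds for $P'$ by smooth base change.

Suppose $(z,c)$ has a centre on $Y'$, and choose $\xi$ for $z$ as in (i). Then $(z,c)$ and the point of the curve given by $\xi$ have the same reduction on $P_W$. Both reduce to points of the graph, so they have the same reduction on $P'_W$. This means $|c-f(\xi)|<|\mu(\xi)|$. By the choice of $e$, the value $|\mu(\xi)|$ is at most the bound in Lemma \ref{disc}. That lemma gives (i) for $P'$.

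\emph{Passing to the limit.} By Lemma \ref{closed} and the two previous steps, the good $P$ are cofinal. Any element of $K(x)^\times$ is a quotient $a/b$ of monomials $a,b\in W[x]$ that are coprime in $K[x]$. Some $t^e$ lies in $(a,b)W[x]$. After blowing up $(a,b,t^e)$, one of $a/b$ and $b/a$ is a regular monomial at each point of $Y$.

Hence the limit of the $Y$ is the Riemann--Zariski space of $\A^1_W$. At a point with valuation ring $W'$, the limit of the monoids of regular monomials is $W'\setminus0$. By Lemma \ref{value}, the map
$$\colim H_n(Y_U\to P)\to\colim G_n(Y_U)$$
comes from a map of sheaves which is an equivalence on stalks. Its source is $H_n(U\to\A_M)$ by (ii), and its target is $G_n(U)$.
\end{proof}

For a presheaf $F$ vanishing on the empty scheme, put $(JF)(Y)=F(Y[1/t])$.

\begin{proposition}\label{motivic}
The sheaves $G_n$ are $\A^1$-invariant, and their bonding maps are equivalences.
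\end{proposition}

\begin{proof}
Both statements can be checked on valuation rings $W$. By continuity we may assume that $W$ has finite rank. We may also assume that $t$ is neither zero nor a unit. If $W[1/t]$ is a field, we apply Lemma \ref{value} and Proposition \ref{line} with $U=\A^1_W$ and $U=\mathbb G_{m,W}$. This suffices because $H_*(-\to\A_M)$ is represented by a motivic spectrum over $W$.

In general put $\fp=\bigcap t^eW$, so that $(W/\fp)[1/t]$ is a field. Let $\Delta_n$ be the fibre of $G_n\to JG_n$. The sheaves $JG_n=J\Gamma(-,\Gm^{\wedge n})$ have the two required properties. So it is enough to show that $\Delta_n(Y)\to\Delta_n(Y\otimes_WW/\fp)$ is an equivalence for $W$-schemes $Y$.

We check this on a henselian valuation ring $W'$ over $W$. Both sides vanish if $t$ is zero or a unit in $W'$. Otherwise the radical $\fp'$ of $\fp W'$ is a prime contained in all $t^eW'$, hence an ideal of $W'[1/t]$. By Lemma \ref{value}, the monoid $\langle t\rangle_{W'\setminus0}$ computes $G_n$ on both $W'$ and $W'/\fp'$. The claim is now Milnor excision for $W'\to W'[1/t]$ and the ideal $\fp'$.
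\end{proof}

\begin{proof}[Proof of Theorem \ref{log}]
We work with $\Gm$-prespectra of presheaves on schemes of finite type over $\Z[t]$. By localization we mean localization with respect to cdh descent, $\A^1$-invariance and the bonding maps. The localization of $F=(\Sigma^\infty\Gm^{\wedge n})_n$ is $\mathbb S=(\Gamma(-,\Gm^{\wedge n}))_n$. Likewise, over any base, the localization of a suspension prespectrum built from smooth schemes is the cohomology theory of the corresponding motivic spectrum \cite{Cis,Kha2}.

The functor $J$ commutes with limits and colimits of presheaves. Hence it commutes with the singular construction and with spectrification. It also commutes with cdh sheafification: it preserves sheaves, and $W[1/t]$ is zero or a henselian valuation ring whenever $W$ is one. Therefore $J\mathbb S$ is the localization of $JF$.

A unit of $R[1/t]$ is a monomial unit on $\A_R[1/t]$. This gives maps
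$$F_n(R[1/t])\to\Gamma(\A_R[1/t],\Gm^{\wedge n})\to H_n(\Spec R\to\A_R),$$
and so a map of prespectra $\sigma\colon JF\to G$. By Proposition \ref{motivic} it extends to a map $s\colon J\mathbb S\to G$. The composite of $s$ with the restriction $G\to JG=J\mathbb S$ is the identity.

We show that $s$ is surjective on the homotopy groups of stalks. By Lemmas \ref{monoid} and \ref{value}, every element of a stalk comes from a scheme $P=\A^k\times\Gm$ as in Lemma \ref{monoid}. So it suffices to factor the map of spectra $H_*(-\to P)\to G$ over $P$ through $s$.

Let $U_a=\{y_a\ne0\}\subset P$. Let $C_a$ be the pushout of the pointed presheaves
$$\Gm\xleftarrow{\ y_a\ }U_{a+}\longrightarrow P_+,$$
and put $C=\bigwedge_aC_a$. The units $y_a$ on $P[1/t]$ define a map $\Sigma^\infty C\to JF_k$ over $P$, and hence a map $\Sigma^\infty C\to\Gm^{\wedge k}\wedge\Lambda_P$ in $\SH(P)$.

The last map is an equivalence. Both sides are smash products over $a$, so we may take $k=1$. Then both sides are extensions of $P/U_1$ by $\Gm$, and the induced endomorphism of $P/U_1$ is the residue of the coordinate $y_1$, which is a unit.

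Thus $H_*(-\to P)\to G$ is determined by a map of presheaves $\Sigma^\infty C\to G_k$. A section of $C$ over $R$ lifts canonically to a monomial section over $\A_R$. By naturality, our map evaluates this lift in $\Gamma(\A_R,\Gm^{\wedge k}\wedge\Lambda_{\A_R})$ and pulls back to $\Spec R$. That is the composite $\Sigma^\infty C\to JF_k\xrightarrow{\sigma}G_k$. So the map factors through $s$.

Hence $G\cong J\mathbb S$. For $W$ and $Q$ as in the theorem and any $t\in Q$, Lemma \ref{value} now gives
$$H_n(\Spec W\to\A_Q)\cong\Gamma(W[1/t],\Gm^{\wedge n}).$$
Taking the colimit over $t$ proves the theorem with any sphere in place of $\MGL\{n\}$. Both sides of the theorem commute with colimits in the coefficient spectrum, and $\MGL$ is cellular.
\end{proof}

\section{Toric approximation}

In this section toric schemes are smooth over $\Z$. The \emph{strata} $P_\sigma$ of a toric scheme $P$ are its orbit closures. We write $x_a$ for the first Chern class of the boundary divisor attached to a ray $a$.

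\begin{lemma}\label{torus}
Let $P$ be a toric scheme.
\begin{enumerate}
\item If $Z\subset P$ is a union of strata, then $\MGL_Z^{p,q}(P)=0$ for $p>2q$. The $L$-module $\MGL^{2*,*}_Z(P)$ is generated by the classes of the strata in $Z$.
\item Let $P$ be open in a projective toric scheme $\bar P$, and let $m>\dim\bar P$. Then $\MGL^{2*,*}(P)$ is generated over $L$ by the $x_a$, for the rays $a$ of $\bar P$, subject to the following relations. Monomials of degree $m$ vanish. The product of a set of $x_a$ vanishes if their divisors have no common point in $P$. The formal sum $\sum_a[\langle\chi,a\rangle](x_a)$ vanishes for every character $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{point}, a split torus over $\Z$ has geometric part $L$ and no cohomology with $p>2q$. Filtering $Z$ by orbits gives (1).

For (2), the kernel of the restriction from $\bar P$ to $P$ is described by (1), so we may assume $P=\bar P$. The presented ring surjects onto $\MGL^{2*,*}(P)$. The latter is free over $L$ on the cells of $P$. Modulo $L_+$ the presentation is the Jurkiewicz--Danilov presentation of the Chow ring, which is free of the same rank. By the graded Nakayama lemma, the presented ring is generated as an $L$-module by that many elements. So the surjection is bijective.
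\end{proof}

Let $T$ be an integral scheme, quasi-projective over a Noetherian ring of finite dimension, with function field $K$. A \emph{chart} $(T,P)$ is a morphism $\phi\colon T\to P$ to a toric scheme which sends the generic point to the torus.

A \emph{refinement} $(T',P')$ is obtained as follows. Choose a finite family $S$ in $K^\times$ and a toric modification $P''$ of $P\times(\P^1)^S$. Let $T'$ be the closure of the generic point in $T\times_PP''$. Let $P'\subset P''$ be an invariant open containing the image of $T'$. The refinements form a cofiltered system, and the $T'$ are cofinal among the modifications of $T$.

\begin{lemma}\label{refine}
Every coherent fractional ideal on $T$ becomes the pullback of an invariant Cartier divisor on some refinement. An invariant divisor whose pullback to $T$ is effective becomes effective on some refinement. Consequently, after refinement:
\begin{enumerate}
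\item a given proper closed subset of $T$ is the preimage of a union of strata;
\item if $\Delta_1,\Delta_2\subsetneq P$ are unions of strata with $\phi^{-1}\Delta_1\subset\phi^{-1}\Delta_2$, then the preimage of $\Delta_1$ lies in the preimage of $\Delta_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the fractional ideal. Choose a line bundle $H$ generated by sections $h_i$, such that $J\otimes H$ is generated by sections $s_i$. Adjoin the nonzero functions $s_i/h_0$ and $h_i/h_0$, and make the two monomial ideals they generate invertible. The quotient of these two ideals pulls back to $J$.

For the second claim, refine until the positive and negative parts of the divisor are disjoint. Then the negative part misses $T'$ and can be removed.

Statement (1) follows. For (2), make $\Delta_1$ and $\Delta_2$ Cartier, and apply the second claim to $N\Delta_2-\Delta_1$ for large $N$.
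\end{proof}

For any morphism $\phi\colon T\to P$ and any $\MGL$-module $N$ over $P$, put
$$\Xi(T,P;N)=\mathrm{cofib}\bigl(\Gamma(P,N)\to\Gamma(T,\phi^*N)\bigr).$$
A \emph{low class} on $(T,P)$ is an element of $\pi_j\Xi(T,P;\MGL\{n\})$ with $j\le1$ and $n$ arbitrary. We put $T_\sigma=\phi^{-1}P_\sigma$.

\begin{theorem}\label{toric}
Every low class on a chart $(T,P)$ vanishes on some refinement.
\end{theorem}

\begin{proof}
We use induction on $\dim T$.

\emph{Step 1. Let $P_\sigma\ne P$ be a stratum and $\beta$ a low class on $(T_\sigma,P_\sigma)$. There is a refinement such that $\beta$ vanishes on $(T'_\rho,P'_\rho)$ for every stratum $P'_\rho$ lying over $P_\sigma$.}

Call a closed subset $C\subset T_\sigma$ \emph{settled} if on some refinement there is a union $\Delta$ of strata over $P_\sigma$ with two properties: the preimage of $\Delta$ contains that of $C$, and $\beta$ vanishes on $(T'_\rho,P'_\rho)$ for all $P'_\rho\subset\Delta$. These properties persist under further refinement, so finite unions of settled sets are settled. By Lemma \ref{refine}(2) it suffices to show that $T_\sigma$ is settled.

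By Noetherian induction, let $C$ be integral with all its proper closed subsets settled. Let $P_\tau\subset P_\sigma$ be the smallest stratum containing $\phi(C)$. Then $(C,P_\tau)$ is a chart of smaller dimension. So $\beta$ vanishes on a refinement $(C',P_C)$, where $P_C$ is open in a toric modification $\bar P_C$ of $P_\tau\times(\P^1)^S$.

Lift the functions in $S$ to units in the local ring of $T$ at the generic point of $C$. Let $P^\tau$ be the union of the invariant affine opens of $P$ meeting $P_\tau$. It has a toric retraction onto $P_\tau$. Choose a refinement $(T_1,P_1)$ of $(T,P)$ which includes the lifted functions and on which the preimage of $P^\tau$ in $P_1$ maps to $\bar P_C$.

There is a closed subset $C_1\subsetneq C$ such that the preimage of $C\setminus C_1$ in $T_1$ maps to $C'$. Then so does the closure $C_2$ of this preimage. By Lemma \ref{refine}(1) we may refine further so that the preimage of $C_2$ is the preimage of a union $\Delta$ of strata. Intersecting $\Delta$ with the preimage of $P_\tau$, we may assume that $\Delta$ lies over $P_\tau$. The strata of $\Delta$ over $\bar P_C\setminus P_C$ do not meet $T'$, and we remove them.

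For each $P'_\rho\subset\Delta$, the map $((T'_\rho)_{\rm red},P'_\rho)\to(T_\sigma,P_\sigma)$ now factors through $(C',P_C)$. So $\beta$ vanishes there. Since $C_1$ is settled, so is $C$.

\emph{Step 2.} Let $j$ denote the inclusion of the torus. At a point of the Riemann--Zariski space with valuation ring $W$, the limit over all refinements of the monoids of regular characters is valuative. It maps to $W\setminus0$ bijectively modulo units. By Theorem \ref{log}, the sheaf defined by the spectra $\Gamma(T',\phi'^*j_*\MGL\{n\})$ is constant. The space is irreducible, so
$$\colim\Gamma(T',\phi'^*j_*\MGL\{n\})\cong\Gamma(K,\MGL\{n\}).$$
The spectrum $\Gamma(P',j_*\MGL\{n\})$ is the cohomology of the torus. By Proposition \ref{point}, its map to $\Gamma(K,\MGL\{n\})$ is bijective on $\pi_i$ for $i\le0$. In the colimit it is surjective on $\pi_1$, since every element of $K^\times$ becomes a character.

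Hence a low class on $(T,P)$ vanishes in $\Xi(T',P';j_*\MGL\{n\})$ for some refinement. We may therefore assume that it comes from $\Xi(T,P;N_P\{n\})$, where $N_P$ is the fibre of $\MGL\to j_*\MGL$.

\emph{Step 3.} The Gysin triangles of the boundary divisors give a finite filtration $0=N_0\to N_1\to\cdots$ of $N_P$ by $\MGL$-modules, with
$$N_k/N_{k-1}=\bigoplus_{\dim\sigma=k}i_{\sigma*}\MGL\{-k\}[k-1].$$
Suppose our class comes from $N_k$. Its image in the graded piece is a family of classes $\beta_\sigma$ on the pairs $(T_\sigma,P_\sigma)$, and these are low since $k\ge1$. Choose a refinement $u\colon P'\to P$ as in Step 1 for all $\beta_\sigma$. Write $N'_k$ for the filtration on $P'$.

The module maps $u^*i_{\sigma*}\MGL\to i_{\sigma'*}\MGL\{b\}[m]$ form the group $\MGL_Z^{2b+m,b}(P'_{\sigma'})$, where $Z=P'_{\sigma'}\cap u^{-1}P_\sigma$. By Lemma \ref{torus}(1) this group vanishes for $m>0$. So $u^*N_P\to N_{P'}$ induces a map $u^*N_k\to N'_k$, and its composite to $N'_k/N'_{k-1}$ factors through $u^*(N_k/N_{k-1})$.

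For $m=0$, the same lemma shows that every such module map is an $L$-linear combination of maps of the following form: restriction to a stratum $P'_\rho$ over $P_\sigma$, followed by a Gysin map. These annihilate $\beta_\sigma$. Thus on the refinement our class comes from $N'_{k-1}$. After $k$ repetitions it is zero.
\end{proof}

\begin{corollary}\label{limit}
Let $T$ be as above.
\begin{enumerate}
\item A class in $\MGL^{p,q}(T)$ with $p>2q$ vanishes on some modification.
\item A class in $\MGL^{2*,*}(T)$ becomes divisorial on some modification.
\item A divisorial class in the kernel of $\vartheta\colon\Omega^*(T)\to\MGL^{2*,*}(T)$ vanishes in $\Omega^*(T')$ for some modification $T'$.
\end{enumerate}
\end{corollary}

\begin{proof}
Start from the chart $T\to\Spec\Z$. By Theorem \ref{toric}, the map
$$\colim\MGL^{p,q}(P')\to\colim\MGL^{p,q}(T')$$
is bijective for $p\ge2q$. Statements (1) and (2) follow from Lemma \ref{torus}.

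In (3), Lemma \ref{refine} lets us write the class as a polynomial in the $x_a$ on some refinement. By the injectivity just noted, we may assume that this polynomial vanishes in $\MGL^{2*,*}(P')$. The relations of Lemma \ref{torus}(2) hold in $\Omega^*(T')$ for large $m$. So the polynomial vanishes there.
\end{proof}

\section{Cobordism of derived schemes}

We first show that classes of rank one in $\Omega^0$ are units. Let $Z$ be a derived scheme, and let $\Theta$ be its set of generic points or, if $Z$ is local, its closed point. For $Y\to Z$ let $b(Y)$ be the largest dimension of a classical fibre over $\Theta$. A negative value means that these fibres are empty.

Let $f\colon Y\to Z$ be projective and quasi-smooth of virtual codimension $c\ge0$. Embed $Y$ with codimension $r\ge1$ in a product $p\colon\Pi\to Z$ of projective spaces, and let $I$ be the fibre of $\cO_\Pi\to\cO_Y$. Let $s_1,\dots,s_r$ be sections of sheaves $I\otimes H_i$, where each $H_i$ is a product of tautological line bundles and a line bundle from $Z$. On the derived blow-up of $Y$, with exceptional divisor $E$, the $s_i$ give sections of $H_i(-E)$. Their derived zero locus $Y'$ is the \emph{residual scheme}. It again has virtual codimension $c$ over $Z$.

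\begin{lemma}\label{link}
Suppose $b(Y)\ge0$. Then
$$[Y]+[Y']=p_*\prod_ic_1(H_i)+\sum_a\lambda_a[Y_a],$$
where $\lambda_a\in L$, and each $Y_a$ has virtual codimension $>c$ and $b(Y_a)<b(Y)$. The first term on the right is divisorial. If the residue fields at $\Theta$ are infinite and $\Pi=\P^N_Z$, the $s_i$ can be chosen so that $b(Y')\le\max(b(Y)-1,-c)$.
\end{lemma}

\begin{proof}
On the blow-up, the class of $Y'$ is $\prod c_1(H_i(-E))$. By the formal group law, (P) and (B), its direct image on $\Pi$ is $\prod c_1(H_i)$ plus the direct image of a class $\gamma\in\Omega^0(Y)$. The class $\gamma$ is a universal series over $L$ in the Chern classes of the $H_i$ and of the normal bundle. Its constant term can be computed with the additive law, and is $-1$.

It remains to treat $f_*\mu$, where $\mu$ is a monomial of positive degree in Chern classes. Take a flag bundle over $Y$, of relative dimension $e$, which splits the normal bundle. By (P), some product of $e$ first Chern classes on it has a unit as its direct image on $Y$. So $\mu$ is an $L$-linear combination of direct images of products of more than $e$ first Chern classes.

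By prime avoidance, every line bundle is the difference of two effective virtual divisors that contain no component of the fibres over $\Theta$. So each factor in such a product can be used to lower the fibre dimension by one. This gives the $Y_a$.

For the last claim, take $H_i=H$ such that $I\otimes H$ is globally generated. A fibre of the blow-up over $\Theta$ is the union of a fibre of $E$, of dimension at most $b(Y)+r-1$, and an open subset of $\P^N$. Take general linear combinations of the generating sections, clearing denominators with an ample line bundle on $Z$. Then $r$ of them lower both dimensions by $r$, and $N-r=-c$.
\end{proof}

\begin{proposition}\label{nil}
\begin{enumerate}
\item If $Z$ is local, then $\Omega^c(Z)=0$ for $c>0$.
\item For any $Z$, the elements of $\Omega^c(Z)$ with $c>0$ are nilpotent, and so are the elements of rank zero in $\Omega^0(Z)$.
\end{enumerate}
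\end{proposition}

\begin{proof}
Let $\ell$ be a prime. A local scheme with finite residue field has a tower of finite \'etale local covers of $\ell$-power degree, whose limit is Noetherian with infinite residue field. Such a cover of degree $m$ is cut out by a section of $\cO(m)$ on $\P^1$, so its class is $m$. An equation that holds over the limit holds at a finite stage. Using two primes $\ell$, we may therefore assume that the residue fields at $\Theta$ are infinite. For (2), note here that a generic point with finite residue field is isolated.

For (1), let $\Theta$ be the closed point. Divisorial classes of positive degree vanish, and $Y$ is empty if $b(Y)<0$. So Lemma \ref{link} and induction on $b(Y)$ give $[Y]=0$.

For (2), let $\Theta$ be the set of generic points. We assume that $Z$ is connected and use induction on $\dim Z$. Let $\alpha$ be as in the statement, and let $\mathfrak s$ be the ideal generated by the $[Y]$ with $b(Y)<0$. Such a $Y$ maps to a closed derived subscheme of smaller dimension, namely the zero locus of a high power of a suitable section of an ample line bundle. By induction and the projection formula, a power of $\alpha$ annihilates $[Y]$. So it suffices to show that $\alpha$ lies in the sum $\mathfrak n$ of $\mathfrak s$ and the nilradical.

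First Chern classes lie in $\mathfrak n$. By Lemma \ref{link} and induction on $b(Y)$, so do all classes of positive degree. The elements of $\mathfrak n$ have rank zero. It remains to show that $[Y]$ is congruent to an integer modulo $\mathfrak n$ when $c=0$.

In this case Lemma \ref{link} says that $[Y]+[Y']$ is congruent to an integer. So we may assume $b(Y)=0$. Pass once more to a residual scheme, using general sections of high degree. By Bertini's theorem we may then assume that $Y\subset\P^N_Z$ is \'etale over the generic points.

Choose linear forms $x_0,x_1$, with coefficients in an ample line bundle on $Z$, such that $x_1/x_0$ embeds the generic fibres of $Y$ in $\A^1$. Replace $Y$ by the divisor $w_0x_1=w_1x_0$ in $Y\times\P^1$. This changes $[Y]$ by $L$-multiples of classes of positive degree.

Over the generic points the new $Y\subset\P^N\times\P^1$ is the graph of a morphism from a divisor in $\P^1$ to $\P^N$. It is therefore cut out by one form in $w$ and $N$ forms that are linear in the coordinates of $\P^N$. After clearing denominators, these $N+1$ equations give sections whose residual scheme has $b(Y')<0$. So $[Y]$ is congruent to an integer.
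\end{proof}

\begin{proposition}\label{divisorial}
Let $T$ be an integral scheme and $Y\to T$ a quasi-smooth closed immersion with nowhere dense image. Then $[Y]$ becomes divisorial on some modification of $T$.
\end{proposition}

\begin{proof}
After a blow-up, the classical scheme underlying $Y$ is a Cartier divisor $D_0$. Then $\cO(D_0)|_{D_0}$ is a subbundle of the normal bundle $N$ of $Y$, restricted to $D_0$. Let $\mathcal Q$ be the quotient. We write $i_D$ for the inclusion of a divisor $D$.

\emph{Excess formula: $[Y]=i_{D_0*}e(\mathcal Q)$.} The blow-up of $D_0\times\infty$ in $T\times\P^1$ maps to the derived blow-up of $Y\times\infty$, by the universal property of the latter \cite{KR}. Pull back the strict transform of $Y\times\P^1$. This gives a cobordism from $Y$ to the zero locus of a section of $N\otimes\cO(1)$ on $\P_{D_0}(\cO(D_0)\oplus\cO)$. The class of that zero locus is
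$$c_1(\cO(D_0)\otimes\cO(1))\cdot e(\mathcal Q\otimes\cO(1)).$$
The first factor is the class of the zero section, on which $\cO(1)$ is trivial. This proves the formula.

\emph{Decomposition formula.} Let $D=D'+D''$ be a sum of effective Cartier divisors on an integral scheme $T$. For $\beta\in\Omega^*(D)$ we claim that
\begin{equation}\label{decomp}
i_{D*}\beta=i_{D''*}(\beta|_{D''})+i_{D'*}(\beta|_{D'})\cdot\gamma
\end{equation}
with $\gamma$ divisorial on $T$.

Blow up $D'\times\infty$ in $T\times\P^1$, with exceptional divisor $E=\P_{D'}(\cO(D')\oplus\cO)$. Let $V$ be the pullback of $D\times\P^1$ minus $E$. This is an effective divisor mapping to $D$, with $V_0=D$. Its fibre $V_\infty$ is the sum of the virtual divisors $D''$ and $V\cap E$, and these meet in the derived intersection $D'\cap D''$.

Apply \eqref{dp} to the fibre product of $V$ with a representative of $\beta$. The last two terms are direct images from projective line bundles over $D'$ of $\beta$ times a first Chern class. By (P) they have the form stated in \eqref{decomp}.

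\emph{Induction.} We prove the following by Noetherian induction on the closed subset $C\subset D_0$. Let $D$ be an effective Cartier divisor on a modification of $T$, contained in the pullback of $D_0$ and supported over $C$. Then $i_{D*}e(\mathcal Q)$ becomes divisorial on a further modification.

A twist of $\mathcal Q$ by a line bundle from $T$ is globally generated, so it is classified by a morphism $g$ from $D_0$ to a Grassmannian. On an open neighbourhood $U\subset T$ of a generic point of $C$, the morphism $g$ extends to a morphism $\tilde g$. Pass to a modification on which $\tilde g$ is defined everywhere and the preimage of $T\setminus U$ is an effective Cartier divisor $F$.

The ideal in $\cO_D$ of the equalizer of $g$ and $\tilde g$ is annihilated by $\cO(-mF)$ for some $m$. After a further blow-up, the ideal $\cO(-D)+\cO(-mF)$ defines a Cartier divisor $D''\le D$. Then $g$ and $\tilde g$ agree on $D'=D-D''$.

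So $\mathcal Q|_{D'}$ is the restriction of a vector bundle on the modification. After one more modification this bundle has a complete flag. The second term of \eqref{decomp} for $\beta=e(\mathcal Q)$ is now divisorial. The first is covered by the induction, since $D''$ is supported over $C\setminus U$.
\end{proof}

Let $\cM(T)\subset\Omega^*(T)$ be the group generated by products of divisorial classes with classes of quasi-smooth closed immersions.

\begin{lemma}\label{embed}
For every $\alpha\in\Omega^*(T)$ there is a tower $\Pi\to T$ of projective line bundles, with a section $\sigma$, such that $\sigma_*\alpha\in\cM(\Pi)$.
\end{lemma}

\begin{proof}
Call such classes embeddable. The groups $\cM$ are preserved by pullback and by direct image along sections of projective line bundles. Taking base changes and fibre products of towers, we see that embeddable classes form a module over the divisorial classes and are preserved by pullback. If $s$ is a section of a projective line bundle and $s_*\alpha$ is embeddable, then so is $\alpha$.

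Let $q\colon\P(\mathcal L\oplus\cO)\to T$ have the two disjoint sections $s_0$ and $s_\infty$, and let $\beta$ be embeddable on the bundle. By the projective bundle formula, $\beta=q^*\alpha_0+s_{0*}\alpha_1$ with $\alpha_0=s_\infty^*\beta$. So $\alpha_0$ and $\alpha_1$ are embeddable. By (P), so is $q_*\beta=\alpha_0\cdot q_*1+\alpha_1$.

The blow-up $\pi$ of a point in $\P^N$ is a bundle of this kind over $\P^{N-1}$. By (B) we have $\pi_*1=1+\lambda[\mathrm{pt}]$ with $\lambda\in L$. By induction on $N$, direct image along $\P^N_T\to T$ therefore preserves embeddable classes. Every generator of $\Omega^*(T)$ is the direct image of the class of a closed immersion into some $\P^N_T$.
\end{proof}

\section{The geometric part of algebraic cobordism}

\begin{theorem}\label{main}
Let $X$ be a regular scheme, quasi-projective over a ring essentially of finite type over a Dedekind domain. Then $\vartheta\colon\Omega^*(X)\to\MGL^{2*,*}(X)$ is an isomorphism, and $\MGL^{p,q}(X)=0$ for $p>2q$.
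\end{theorem}

\begin{proof}
We may assume that $X$ is connected. By Theorem \ref{lci}, every modification of $X$ is dominated by a quasi-smooth one, $f\colon Y\to X$. The class $u=f_*1\in\Omega^0(X)$ has rank one, so it is a unit by Proposition \ref{nil}(2). In both theories we have $f_*f^*\alpha=u\alpha$. Hence a class on $X$ which vanishes on a modification is zero. With Corollary \ref{limit}(1) this gives the vanishing statement.

Let $\alpha\in\MGL^{2*,*}(X)$. By Corollary \ref{limit}(2) we can choose $f$ so that $f^*\alpha=\vartheta(\gamma)$ with $\gamma$ divisorial. Then $\alpha=\vartheta(u^{-1}f_*\gamma)$. So $\vartheta$ is surjective.

Let $\alpha\in\Omega^*(X)$ lie in the kernel of $\vartheta$, and choose $\sigma\colon X\to\Pi$ as in Lemma \ref{embed}. After adding one more step to the tower, the closed immersions occurring in $\sigma_*\alpha$ have nowhere dense image. By Proposition \ref{divisorial}, the class $\sigma_*\alpha$ becomes divisorial on a modification of $\Pi$. It lies in the kernel of $\vartheta$, so by Corollary \ref{limit}(3) it vanishes on a further modification. Since $\Pi$ is regular, the first paragraph gives $\sigma_*\alpha=0$. Pushing forward to $X$ gives $\alpha=0$.
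\end{proof}

\begin{theorem}\label{voev}
For every regular local ring $R$ the natural map $L\to\MGL^{2*,*}(\Spec R)$ is an isomorphism.
\end{theorem}

\begin{proof}
By a theorem of Popescu \cite{Pop}, $R$ is a filtered colimit of regular local rings essentially of finite type over $\Z$. By continuity we may assume that $R$ is one of these. Restriction to the fraction field and Proposition \ref{point} show that the map is injective.

Write a given class as $\vartheta(u^{-1}f_*\gamma)$, as in the previous proof. The divisorial class $\gamma$ is the sum of an element $\lambda\in L$ and an $L$-linear combination of classes of positive degree. The direct images of the latter vanish by Proposition \ref{nil}(1). So $f_*\gamma=\lambda u$, and the given class is $\lambda$.
\end{proof}

\begin{corollary}
Let $E$ be the motivic Landweber spectrum attached to a Landweber exact graded $L$-algebra $E_*$. For $X$ as in Theorem \ref{main} we have
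$$E^{2*,*}(X)\cong\Omega^*(X)\otimes_LE_*.$$
For every regular local ring $R$ we have $E^{2*,*}(\Spec R)\cong E_*$.
\end{corollary}

\begin{proof}
By construction, the bigraded coefficients of $E$ over any base are obtained from those of $\MGL$ by tensoring over $L$ with $E_*$.
\end{proof}

\end{document}
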